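\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\NN}{\mathbb N}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Fix}{Fix}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem*{claim}{Claim}

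\title{Generic conservative diffeomorphisms obey no law}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider volume-preserving and symplectic diffeomorphisms of class $C^r$, $1\le r<\infty$, on a closed manifold. For a dense set of such diffeomorphisms $f$, no group of volume-preserving $C^r$ diffeomorphisms that strictly contains $\langle f\rangle$ satisfies a law. In particular no such group is solvable, and $f$ has trivial centralizer among conservative diffeomorphisms. For generic $f$, every such group that contains $f$ and satisfies a law lies in the closure of $\langle f\rangle$. It equals $\langle f\rangle$ if $r=1$, if the manifold is a surface, or if its Euler characteristic is non-zero.

\medskip
\noindent{\bf Key words:} Trivial centralizer, group laws, solvable groups, conservative dynamics, $C^r$ generic properties.
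\end{abstract}

\section*{Introduction}

A diffeomorphism $f$ of a closed connected manifold $M$ has \emph{trivial centralizer} in a given group if the only elements of that group commuting with $f$ are those of $\langle f\rangle=\{f^n:n\in\ZZ\}$. Smale \cite{Sm} asked whether this is a dense, or a generic, property in $\Diff^r(M)$. Among the known answers are the following:
\begin{itemize}
\item the property is open and dense on the circle for $r\ge2$ \cite{Ko};
\item it is generic in large classes of Axiom A diffeomorphisms, for $r=1$ \cite{To} and for $r=\infty$ \cite{PY};
\item it is generic among $C^1$ volume-preserving diffeomorphisms and among $C^1$ symplectomorphisms \cite{BCW1,BCW2} (see \cite{Bu} for a partial result on $S^2$ in high regularity);
\item it is generic in $\Diff^1(M)$ \cite{BCW3}, although it fails densely in some open set \cite{BCVW}.
\end{itemize}
To have trivial centralizer is to lie in no abelian group larger than $\langle f\rangle$. Bonatti, Crovisier and Wilkinson proposed to treat other groups in the same way:

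\begin{question}[{\cite[Section 1.2]{BCW3}}]\label{q}
\begin{enumerate}
\item For an element $a$ of a finitely presented group $G$, how many diffeomorphisms represent $a$ in some faithful action of $G$?
\item Is there a diffeomorphism $f$ that generates a free product with every $g\notin\langle f\rangle$?
\end{enumerate}
\end{question}

They note that the set in the first part is meagre in $\Diff^1(M)$ for non-cyclic abelian and nilpotent groups. A generic \emph{pair} of diffeomorphisms generates a free group, by transversality \cite{Gh}. The difficulty in Question~\ref{q} is that $g$ is chosen after $f$.

The second part cannot hold literally: if $g$ is supported in a ball disjoint from its image under $f$, then $g$ commutes with $fgf^{-1}$. If the ball is wandering, $\langle f,g\rangle$ is even metabelian. We show that for conservative diffeomorphisms, in every finite regularity, there are no relations that hold throughout the group $\langle f,g\rangle$.

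\subsection*{A) Groups that contain a generic conservative diffeomorphism}

From now on $M$ is closed and connected, of dimension $d\ge2$, and $\omega$ is either a smooth volume form or a smooth symplectic form. Let $\mu$ be the associated volume, normalized to be a probability measure. The groups of $C^r$ diffeomorphisms preserving $\omega$ and $\mu$ are denoted by $\Diff^r_\omega(M)\subset\Diff^r_\mu(M)$; they carry the $C^r$ topology.

A group $G$ \emph{satisfies a law} if there is a non-trivial reduced word $v$ such that $v(a,b)=1$ for all $a,b\in G$. (More variables give nothing new, since every free group of finite rank embeds in the one of rank two.) Virtually solvable groups, $n$-Engel groups and groups of finite exponent all satisfy laws.

\begin{theorem}\label{t.main}
Let $r\ge1$ be an integer.
\begin{enumerate}
\item[(a)] There is a dense set $\cD\subset\Diff^r_\omega(M)$ such that, for $f\in\cD$, the only subgroup of $\Diff^r_\mu(M)$ that contains $f$ and satisfies a law is $\langle f\rangle$.
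\item[(b)] There is a residual set $\cR\subset\Diff^r_\omega(M)$ such that, for $f\in\cR$, every subgroup $G$ of $\Diff^r_\mu(M)$ that contains $f$ and satisfies a law lies in the $C^{r-1}$ closure of $\langle f\rangle$. In particular $G$ is abelian. If $f\in\cR$ has a periodic point, then $G=\langle f\rangle$.
\end{enumerate}
\end{theorem}

The proof allows the elements of $G$ to be merely $C^{r-1,1}$; for $r=1$ this means bi-Lipschitz.

\begin{corollary}\label{c.main}
Assume that $r=1$, or that $d=2$, or that $\chi(M)\neq0$. Then for generic $f\in\Diff^r_\omega(M)$ and every $g\in\Diff^r_\mu(M)\setminus\langle f\rangle$, the group $\langle f,g\rangle$ satisfies no law.
\end{corollary}

In the conservative setting, the set in the first part of Question~\ref{q} is thus meagre, on every manifold and for every finite $r$, as soon as $G$ is non-abelian and satisfies a law. No finite presentation is needed, and one residual set works for all these groups.

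\subsection*{B) Centralizers and normalizers}

For the law $aba^{-1}b^{-1}$ and $r=1$, Corollary~\ref{c.main} is the main theorem of \cite{BCW2}. For $r\ge2$, the same law answers the conservative form of Smale's question: trivial centralizers (in $\Diff^r_\mu(M)$) are dense in $\Diff^r_\omega(M)$, and they are generic in the cases of the corollary.

More is true. If $f$ normalizes a group $H$ satisfying a law, then $H\langle f\rangle$ satisfies a law too, since its commutator subgroup lies in $H$. Hence a diffeomorphism $f\in\cD$ normalizes no solvable group and no finite group of conservative diffeomorphisms, apart from the subgroups of $\langle f\rangle$.

Our method does not reach the following cases.

\begin{question}
Can the closure be removed from Theorem~\ref{t.main}(b) when $r\ge2$, $d\ge3$ and $\chi(M)=0$? Does the theorem hold for $r=\infty$?
\end{question}

\subsection*{Structure of the paper}

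Section~\ref{s.strings} introduces the short string property, shows that it excludes laws, and reduces Theorem~\ref{t.main} to a perturbation result. That result is proved in Section~\ref{s.perturb}. Appendix~\ref{a.periodic} contains a standard fact about periodic points.

\section{The short string property}\label{s.strings}

If $g$ commutes with $f$, the identity $g^{-1}f^{-n}gf^n=\id$ links two long orbit segments of $f$ by two maps of bounded size. The unbounded distortion property of \cite{BCW1} forbids this by comparing Jacobians along stable manifolds. A general law links many orbit segments, and its letters have no reason to respect stable manifolds. We therefore use a property that applies to any closed chain of segments and needs no periodic points: a long segment in such a chain has to meet another segment of the chain.

The reduction of a relation to one whose trajectory does not meet itself is in the spirit of \cite{Gh,Ab}. The use of compact families of maps $g$ with Lipschitz bounds comes from \cite{BCW3}.

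\subsection{Words and strings}

Embed $M$ in some $\RR^D$, give it the induced metric and connection $\nabla$, and regard self-maps of $M$ as maps into $\RR^D$. Tensors are measured in Hilbert--Schmidt norm, and $\|F\|_k=\max_{0\le i\le k}\operatorname{ess\,sup}|\nabla^iF|$. We fix $r$ and set
$$\dist(f,g)=\|f-g\|_{r-1}.$$
The topology defined by this distance will be called \emph{weak}. It makes the $C^{r-1}$ diffeomorphisms (the homeomorphisms, if $r=1$) a topological group.

We will often use the following consequence of the chain rule. Let $F\colon M\to\RR^D$ be $C^r$, and let $\theta_n$ be diffeomorphisms that are bounded in $C^r$ and converge weakly to the identity. Then, uniformly on compact subsets of any chart,
\begin{equation}\label{e.comp}
\nabla^r(F\circ\theta_n)=\nabla^rF+DF\cdot D^r(\theta_n-\id)+o(1).
\end{equation}

Let $\cK(K)$ be the set of $\mu$-preserving homeomorphisms $g$ such that $g$ and $g^{-1}$ are $C^{r-1,1}$ and $\|g^{\pm1}\|_r\le K$. It is weakly compact, by the Arzel\`a--Ascoli theorem. Every element of $\Diff^r_\mu(M)$ belongs to some $\cK(K)$.

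Consider a word
\begin{equation}\label{e.word}
w=f^{n_k}g_kf^{n_{k-1}}\cdots g_2f^{n_1}g_1f^{n_0},\qquad k\ge1.
\end{equation}
The maps $g_j$ are its \emph{letters}. We write $w_j=f^{n_{j-1}}g_{j-1}\cdots g_1f^{n_0}$, so that in the computation of $w(x)$ the letter $g_j$ is applied at $w_j(x)$. The \emph{string} $S_j(x)$ is the orbit segment of $|n_j|+1$ points, endpoints included, that is traversed while $f^{n_j}$ is applied.

\begin{definition}
A word $w=g_kf^{n_{k-1}}\cdots g_1f^{n_0}$ with $n_0\ge1$ is a \emph{simple relation at $x$} if
\begin{itemize}
\item $w$ is the identity in a neighborhood of $x$;
\item the $n_0+1$ points of $S_0(x)$ are distinct, and none of them lies in $S_j(x)$ for $1\le j\le k-1$.
\end{itemize}
The integer $n_0$ is called its \emph{length}.
\end{definition}

\begin{definition}
Let $K\ge1$ and $N\colon\NN\to\NN$. A $\mu$-preserving homeomorphism $f$ has the \emph{short string property} for $(K,N)$ if:
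\begin{enumerate}
\item[(S1)] $\Fix(f^n)$ is totally disconnected for every $n\ge1$;
\item[(S2)] for every $\ell\ge1$, each simple relation with at most $\ell$ letters, all in $\cK(K)$, has length less than $N(\ell)$.
\end{enumerate}
\end{definition}

Since $d\ge2$, the complement of a closed totally disconnected subset of $M$ is dense and connected \cite[Chapter IV]{HW}.

\subsection{Short strings exclude laws}

In this subsection $f$ has the short string property for $(K,N)$. We write $\cK=\cK(K)$ and $N_0=N(1)$. Open sets are understood to be non-empty, except for the sets $A(g)$ below.

\begin{lemma}\label{l.power}
If $g\in\cK$ agrees with $f^m$ on an open set, then $|m|<N_0$.
\end{lemma}

\begin{proof}
Passing to inverses if necessary, we may assume $m\ge1$. By (S1) the open set contains a point $x$ such that $x,\dots,f^m(x)$ are distinct. Then $g^{-1}f^m$ is a simple relation at $x$.
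\end{proof}

\begin{lemma}\label{l.reduced}
Let $w$ be a word \eqref{e.word} with $k\le\ell$ letters in $\cK$, such that $|n_j|\ge N(\ell)$ for $0<j<k$. If $w=\id$ on an open set $U$, then some $g_j$ agrees with a power of $f$ on an open subset of $w_j(U)$.
\end{lemma}

\begin{proof}
We use induction on $k$; the case $k=1$ is immediate. Let $k\ge2$. The points of the strings are finitely many continuous functions of $x$. After shrinking $U$, any two of these functions agree either everywhere or nowhere on $U$. By (S1), two points of the same string agree nowhere.

Suppose that a point of $S_i$ agrees with a point of $S_j$, where $i<j$ and $(i,j)\ne(0,k)$. The part of $w$ between these points has the form
$$f^pg_jf^{n_{j-1}}\cdots f^{n_{i+1}}g_{i+1}f^q,$$
and it is the identity on the corresponding image of $U$. It has fewer than $k$ letters, so the induction hypothesis gives the conclusion.

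Otherwise $S_1$ is disjoint from all the other strings. If $n_1>0$, the cyclic permutation $g_1f^{n_0+n_k}g_k\cdots g_2f^{n_1}$ is a simple relation at every point of $g_1w_1(U)$, because the string of $f^{n_0+n_k}$ is contained in $S_0\cup S_k$. If $n_1<0$, we use instead the cyclic permutation of $w^{-1}$ that starts with $f^{-n_1}$. Both cases contradict (S2).
\end{proof}

For $g\in\cK$ we introduce the open, possibly empty, set
$$A(g)=\{y\in M:\ g(y)\ne f^m(y)\text{ for all }|m|<N_0\}.$$
It satisfies $A(g^{-1})=g(A(g))$. By Lemma~\ref{l.power}, $g$ agrees with a power of $f$ on no open subset of $A(g)$.

\begin{lemma}\label{l.witness}
Let $w$ be a word \eqref{e.word} with $k\le\ell$ letters in $\cK$, let $x\in M$, and let $J=\{j:w_j(x)\in A(g_j)\}$. Assume that $J\neq\emptyset$ and that
\begin{equation}\label{e.sums}
|n_i+\dots+n_{j-1}|\ge N(\ell)+\ell N_0
\end{equation}
whenever $1\le i<j\le k$ and no element of $J$ lies strictly between $i$ and $j$. Then $w\neq\id$.
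\end{lemma}

\begin{proof}
Choose a neighborhood $U$ of $x$ with $w_j(U)\subset A(g_j)$ for $j\in J$. Pass to a smaller open set, still denoted by $U$, such that for each $j$ one of two things happens: either $g_j=f^{m_j}$ on $w_j(U)$, or $g_j$ is a power of $f$ on no open subset of $w_j(U)$. In the first case $|m_j|<N_0$. The indices in $J$ are in the second case.

Replace each letter of the first kind by $f^{m_j}$. The new word agrees with $w$ on $U$ and has at least one letter. By \eqref{e.sums}, the exponents between its consecutive letters are at least $N(\ell)$ in absolute value. By Lemma~\ref{l.reduced} it is not the identity on $U$.
\end{proof}

Recurrence now lets us apply Lemma~\ref{l.witness} to an arbitrary law.

\begin{proposition}\label{p.law}
If $g\in\cK$ and $\langle f,g\rangle$ satisfies a law, then $g=f^m$ for some $|m|<N_0$.
\end{proposition}

\begin{proof}
Let $A=A(g)$, and suppose first that $A$ is empty. The set $M\setminus\Fix(f^{(2N_0)!})$ is connected and dense. It is partitioned by the finitely many relatively closed sets $\{g=f^m\}$, $|m|<N_0$. One of them is therefore dense in $M$, and $g=f^m$.

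Suppose now that $A\neq\emptyset$. Given a reduced word $v$ of length $L\ge1$, we will find $a,b\in\langle f,g\rangle$ with $v(a,b)\ne\id$.

Let $Y=\bigcup_{n\in\ZZ}f^n(A)$. Outside $Y$, the map $g$ sends each point into its own $f$-orbit, so $g(M\setminus Y)\subset M\setminus Y$. As $g$ preserves $\mu$, the set $Y$ is invariant under $\langle f,g\rangle$ up to null sets. Put $\delta=\mu(Y)/L$. By Poincar\'e recurrence there is $T\ge1$ with
$$\mu\Big(Y\setminus\bigcup_{t=0}^Tf^{-t}(A)\Big)\le\delta/2.$$
Fix an integer $q\ge2(T+1)/\delta$.

\begin{claim}
For every integer $P\ge T$ there is a word $f^{p_q}gf^{p_{q-1}}\cdots gf^{p_0}$, with all $p_i\in[P,2P]$, such that the set of $y\in Y$ for which none of its $q$ letters is applied in $A$ has measure less than $\delta$.
\end{claim}

Assume that $p_0,\dots,p_{i-1}$ have been chosen, with $i<q$. Let $R$ be the image under $gf^{p_{i-1}}\cdots gf^{p_0}$ of the set of those $y\in Y$ for which no letter has yet been applied in $A$. (For $i=0$ take $R=Y$.) If $\mu(R)<\delta$, take $p_i=P$. Otherwise, since $f^P(R)\subset Y$ up to a null set, there is $t\in\{0,\dots,T\}$ with
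$$\mu(f^{P+t}(R)\cap A)\ge\frac{\delta}{2(T+1)}\ge\frac1q,$$
and we take $p_i=P+t$. The remaining measure thus drops by at least $1/q$ at each step until it is less than $\delta$. Taking $p_q=P$ proves the claim.

Set $\ell=qL$ and $P=\max(T,N(\ell)+\ell N_0)$. Let $a$ be given by the claim for $P$, and $b$ by the claim for $Q=(2q+3)P$. Then $w=v(a,b)$ is a product of $L$ \emph{blocks} $a^{\pm1},b^{\pm1}$, and it is a word \eqref{e.word} with $\ell$ letters $g^{\pm1}$. For each block, the set of $x\in Y$ such that $J$ contains no index of that block has measure less than $\delta$. This follows from the invariance of $\mu$ and $Y$ and, for inverse blocks, from $A(g^{-1})=g(A)$. Hence there is $x\in Y$ for which $J$ meets every block.

It remains to check \eqref{e.sums}. If no element of $J$ lies strictly between $i$ and $j$, these indices belong to one block or to two adjacent blocks. For one block, or two equal blocks, the sum in \eqref{e.sums} is a non-empty sum of terms of the same sign, each at least $P$ in absolute value. Since $v$ is reduced, the only other possibility is one block $a^{\pm1}$ and one block $b^{\pm1}$. The latter contributes at least one exponent, so the absolute value of the sum is at least $Q-2(q+1)P=P$. Lemma~\ref{l.witness} gives $v(a,b)\ne\id$.
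\end{proof}

\subsection{Weak closures and the Baire argument}

We will obtain the short string property for weak limits of $C^r$-small perturbations. For small $\eps>0$ let
$$\cB_0(\eps)=\{\psi\in\Diff^r_\omega(M):\ \|\psi-\id\|_r<\eps,\ \|\psi-\id\|_{r-1}<\eps^2\}.$$
This is an open neighborhood of the identity in $\Diff^r_\omega(M)$, contained in some $\cK(K)$. Its weak closure $\cB(\eps)$ is a compact metric space, and so a Baire space. The elements of $\cB(\eps)$ are only $C^{r-1,1}$.

\begin{theorem}[Main perturbation result]\label{t.perturb}
There is $\eps_0>0$ such that, for every $K\ge1$ and $\eps\in(0,\eps_0)$, there is a function $N=N_{K,\eps}$ with the following property. For every $f_0\in\Diff^r_\omega(M)$, the set of $\psi$ such that $f_0\psi$ has the short string property for $(K,N)$ is residual in $\cB(\eps)$.
\end{theorem}

To return to $C^r$ diffeomorphisms, we keep a finite part of the information, which is stable under weakly small perturbations.

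\begin{proposition}\label{p.finite}
Let $f_0\in\Diff^r_\omega(M)$, $K\ge1$, $\eps\in(0,\eps_0)$ and $c>0$. Let $L\ge1$ and $N''\ge N'\ge N_{K,\eps}(1)$ be integers. There are $\psi\in\cB_0(\eps)$, as weakly close to the identity as we wish, a weak neighborhood $\cW$ of $f_0\psi$, and $\delta>0$, such that every $f\in\cW$ satisfies:
\begin{enumerate}
\item if $g\in\cK(K)$ and $\langle f,g\rangle$ satisfies a law of length at most $L$, then $\dist(g,f^m)<c$ for some $|m|<N'$;
\item $\dist(g,f^m)>\delta$ for all $g\in\cK(K)$ and $N'\le|m|\le N''$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose $\psi_*\in\cB(\eps)$ near the identity such that $f_*=f_0\psi_*$ has the short string property. We show that 1 and 2 hold in a weakly open neighborhood $\cW$ of $f_*$. This is enough, since $\cB_0(\eps)$ is dense in $\cB(\eps)$.

Suppose that 1 fails for a sequence $(f_n,g_n)$ with $f_n\to f_*$. After extraction, the law does not depend on $n$ and $g_n$ converges to some $g\in\cK(K)$. Each instance of the law passes to the limit, so $g=f_*^m$ with $|m|<N'$ by Proposition~\ref{p.law}. Then $\dist(g_n,f_n^m)\to0$, a contradiction.

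By Lemma~\ref{l.power}, $f_*^m$ lies outside the compact set $\cK(K)$ when $|m|\ge N'$. This gives 2.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.main}(a)]
Let $f_0\in\Diff^r_\omega(M)$. Fix numbers $\eps_i\in(0,\eps_0)$, $i\ge1$, with small sum, and an increasing sequence of integers $N_i\ge N_{i,\eps_i}(1)$. We define $f_i=f_{i-1}\psi_i$, $\cW_i$ and $\delta_i$ inductively, by applying Proposition~\ref{p.finite} to $f_{i-1}$ with
$$K=L=i,\quad\eps=\eps_i,\quad N'=N_i,\quad N''=N_{i+1},\quad c=c_i=\min(1/i,\delta_1,\dots,\delta_{i-1}).$$
If $\psi_i$ is weakly close enough to the identity, \eqref{e.comp} gives
$$\|f_i-f_{i-1}\|_r\le C\eps_i\|f_{i-1}\|_1,$$
where $C$ depends only on $M$ and $r$. So $f_i$ converges in $C^r$ to some $f\in\Diff^r_\omega(M)$, which is close to $f_0$ if $\sum\eps_i$ is small. We also make $\dist(f_i,f_{i-1})$ decrease fast enough that $f$ belongs to every $\cW_i$.

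Let $g\in\Diff^r_\mu(M)$ be such that $\langle f,g\rangle$ satisfies a law. Choose $j$ larger than the length of the law and such that $g\in\cK(j)$. For each $i>j$ there is $m_i$ with $|m_i|<N_i$ and $\dist(g,f^{m_i})<c_i$. If $|m_i|\ge N_j$, then $N_h\le|m_i|\le N_{h+1}$ for some $j\le h<i$, and so $\dist(g,f^{m_i})>\delta_h\ge c_i$. This is impossible. Thus $(m_i)$ is bounded, and since $c_i\to0$ the map $g$ is a power of $f$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.main}(b) and of Corollary~\ref{c.main}]
Let $\cO_i\subset\Diff^r_\omega(M)$ be the interior of the set of $f$ with the following property: if $g\in\cK(i)$ and $\langle f,g\rangle$ satisfies a law of length at most $i$, then $g$ is at weak distance less than $1/i$ from a power of $f$. Proposition~\ref{p.finite}, with $\eps$ arbitrarily small, shows that $\cO_i$ is dense. For $f\in\bigcap_i\cO_i$, every group $G$ as in the statement lies in the weak closure of $\langle f\rangle$, which is abelian.

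Let $\cH$ be the open set of $f\in\Diff^r_\omega(M)$ that have a periodic point $p$, of some period $n$, such that $D_pf^n$ has no eigenvalue equal to $1$ and has an eigenvalue of modulus less than $1$. For $f\in\cH$ the group $\langle f\rangle$ is weakly closed. Indeed, otherwise $f^{n_i}\to\id$ uniformly for some sequence $n_i\to+\infty$. Every point would then be recurrent, which is false on the strong stable manifold of $p$.

We set $\cR=\bigcap_i\cO_i\setminus\partial\cH$. By Lemma~\ref{l.periodic}, every $f\in\cR$ with a periodic point belongs to $\cH$. This proves (b).

For the corollary, it suffices by Lemma~\ref{l.periodic} to know that diffeomorphisms with a periodic point are dense. For $r=1$ this follows from the conservative closing lemma \cite{PR}. For $d=2$ it follows from the density of smooth area-preserving maps \cite{Ze} and the $C^\infty$ closing lemma for such maps \cite{CPZ,EH}. If $\chi(M)\ne0$, every homeomorphism of $M$ has a periodic point \cite{Fu}.
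\end{proof}

\section{Proof of Theorem~\ref{t.perturb} (Main perturbation result)}\label{s.perturb}

Suppose that a simple relation survives all perturbations. We add a small, rapidly oscillating wave to $f$ at one point of the long string. The other strings do not see this wave, so the letters have to cancel it. We show that this increases the $L^2$ norm of their $r$-th derivatives, by an amount that does not depend on the derivatives of the iterates of $f$. Each point of the string can contribute a definite increase, while the norms of the letters are bounded. The length of the string is therefore bounded.

Three known ideas enter here. Adding waves inside a weakly compact Baire space is the method of convex integration, as in \cite{DS}. The constraint on weak limits of oscillating derivatives is that of compensated compactness \cite{Ta}. Forcing a Lipschitz map to pay a definite amount at each of many scales is the principle of \cite{BK,McM}.

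\subsection{Preliminaries}

\paragraph{\em Conservative charts.}
By the theorems of Darboux and Moser, $M$ has a finite atlas in which $\omega$ is the standard form. We take each chart to be a relatively compact part of a larger one, and use only charts of this atlas. Maps preserving $\mu$ preserve Lebesgue measure in these charts; the measure of a set $B$ is written $|B|$. There is $K_1=K_1(K)\ge1$ such that, read in charts,
$$|Dg^{\pm1}|\le K_1\quad\text{and}\quad|D^rg|\le K_1\qquad\text{for all }g\in\cK(K).$$

Call \emph{potential} a $(d-2)$-form in the volume-preserving case, and a function in the symplectic case. A compactly supported potential $\beta$ defines a vector field $X$ by $i_X\omega=d\beta$, and the flow of $X$ preserves $\omega$.

\paragraph{\em Make room for a perturbation.}
Write $T\psi=\nabla^r(\psi-\id)$. A map $\psi\in\cB_0(\eps)$ may have $|T\psi|$ close to $\eps$ at the place where we want to perturb it. The next lemma removes this difficulty and determines $\eps_0$.

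\begin{lemma}\label{l.room}
There is $\eps_0>0$ with the following property. For $\eps<\eps_0$, $\psi\in\cB_0(\eps)$ and $y\in M$, there is $\theta\in\Diff^\infty_\omega(M)$ fixing $y$ such that
$$\psi\theta\in\cB_0(\eps)\quad\text{and}\quad|T(\psi\theta)(y)|<\eps/4.$$
It can be chosen weakly arbitrarily close to the identity and supported in an arbitrarily small neighborhood of $y$.
\end{lemma}

\begin{proof}
Constants in this proof depend only on $r$ and on $M$ with its atlas. For small $\eps$, some chart contains $y$ and $\psi(y)$. Translate it so that $y=0$, and write $\psi=\id+u$. The derivatives of $u$ of order less than $r$ are $O(\eps^2)$, and $D^ru=O(\eps)$.

The equation $\psi^*\omega=\omega$ expresses the Lie derivative $L_u\omega$ as a polynomial in $Du$ with no constant or linear term. Differentiating $r-1$ times, we see that the homogeneous part $u_r$ of degree $r$ in the Taylor expansion of $u$ at $0$ satisfies $L_{u_r}\omega=O(\eps^2)$. By linear algebra there is a homogeneous polynomial vector field $Z$ of degree $r$ with $L_Z\omega=0$ and $Z-u_r=O(\eps^2)$. It has a polynomial potential depending linearly on $Z$. Multiplying this potential by a fixed bump function gives a compactly supported vector field $X$ which equals $Z$ near $0$ and is $O(\eps)$ in $C^{r+1}$.

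For $t\in(0,1]$, let $\theta_s$ be the time $-t$ map of the field $s^rX(\cdot/s)$. It fixes $0$, its support shrinks to $0$, and it tends weakly to the identity as $s\to0$. Rescaling by $s$ shows that
$$D^r(\theta_s-\id)=-t\,(D^rX)(\cdot/s)+O(t^2\eps^2).$$
Let $\iota\colon\RR^d\to\RR^D$ be the derivative at $0$ of the embedding of $M$. We have $T\psi(y)=\iota\, D^rX(0)+O(\eps^2)$, and \eqref{e.comp} gives, on the support of $\theta_s$,
$$T(\psi\theta_s)=T\psi(y)-t\,\iota\,(D^rX)(\cdot/s)+O(t\eps^2)+o(1).$$
Put $\tau=|T\psi(y)|$. There is thus a constant $C_1\ge1$ such that
\begin{align*}
|T(\psi\theta_s)|&\le\tau+C_1t\eps+o(1)\quad\text{on the support of }\theta_s,\\
|T(\psi\theta_s)(y)|&\le(1-t)\tau+C_1t\eps^2+o(1).
\end{align*}
Take $\eps_0<1/(16C_1)$ and $t=(\eps-\tau)/(2C_1\eps)$. For small $s$, the map $\psi\theta_s$ belongs to $\cB_0(\eps)$, and if $\tau\ge\eps/4$ the value at $y$ has dropped by at least $t\eps/8$. We repeat this operation, with the same $t$, until the value is less than $\eps/4$.
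\end{proof}

\paragraph{\em Choose the directions.}
Fix $\ell\ge1$. Let $\Xi$ be a set of $\ell(d-1)+1$ unit linear forms on $\RR^d$, any $d$ of which are independent.

\begin{lemma}\label{l.directions}
There is $\kappa=\kappa(\ell)\in(0,1]$ such that, for any $A_1,\dots,A_k\in GL(d,\RR)$ with $k\le\ell$, some $\xi\in\Xi$ satisfies $|\xi\circ A_j^{-1}|\ge\kappa\|A_j^{-1}\|$ for all $j$. Here $\|\cdot\|$ is the operator norm.
\end{lemma}

\begin{proof}
A unit vector is annihilated by at most $d-1$ elements of $\Xi$. The continuous function $\max_\xi\min_j|\xi(u_j)|$ of $\ell$ unit vectors is therefore positive, and has a positive minimum $\kappa$. Apply this with $u_j$ along the longest axis of the image of the unit ball under $A_j^{-1}$.
\end{proof}

\paragraph{\em Waves.}
For each $\xi\in\Xi$ choose a constant potential $\beta_\xi$ and a unit vector $v_\xi$ such that $\xi\wedge\beta_\xi=i_{v_\xi}\omega$. Let $S$ be the translate of the cosine with $S^{(r+1)}=\cos$. Given a smooth function $\chi$ with values in $[0,1]$, compactly supported in a chart, let $X_n$ be the vector field with potential
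$$n^{-r-1}\chi(x)\sum_{\xi\in\Xi}S(n\xi(x))\,\beta_\xi.$$
For $a\in(0,1]$, the time $a$ maps $\theta_n$ of the fields $X_n$ are the \emph{waves of amplitude $a$ and profile $\chi$}. They preserve $\omega$, are supported in the support of $\chi$, and tend weakly to the identity.

In the coordinate $nx$, the field $X_n$ is $n^{1-r}$ times a field whose $C^{r+1}$ norm is bounded, for large $n$, independently of $\chi$. It follows that
\begin{equation}\label{e.wave}
D^r(\theta_n^{\pm1}-\id)=\pm a\chi\sum_{\xi\in\Xi}\cos(n\xi(x))\,v_\xi\otimes\xi^{\otimes r}+O(a^2)+o(1)
\end{equation}
uniformly as $n\to\infty$. The constant in $O(a^2)$ depends only on $d$, $r$ and $\ell$.

\subsection{The cost of cancelling one wave}

We consider the following situation. The maps $F_0,\dots,F_k$ belong to $\Diff^r_\mu(M)$, with $k\le\ell$. The set $B$ is a compact subset of a chart with boundary of measure zero, and $\theta_n$ are waves of amplitude $a$ whose profile $\chi$ is supported in the interior of $B$. The maps $g_{j,n}\in\cK(K)$ converge weakly to $g_j$ and satisfy
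\begin{equation}\label{e.relation}
F_k\,g_{k,n}\,F_{k-1}\cdots F_1\,g_{1,n}\,F_0\,\theta_n=\id\quad\text{on }B.
\end{equation}
Set $w_{j,n}=F_{j-1}g_{j-1,n}\cdots g_{1,n}F_0$ and let $w_j$ be its limit. We assume that each of the sets $w_j(B)$ and $g_jw_j(B)$ lies in a chart, and we read all maps in these charts.

\begin{proposition}\label{p.cost}
There is $c>0$, depending only on $K$ and $\ell$, such that
$$\liminf_{n\to\infty}\sum_j\int_{w_{j,n}(B)}|D^rg_{j,n}|^2\ \ge\ \sum_j\int_{w_j(B)}|D^rg_j|^2+c\,a^2\,|\{\chi=1\}|$$
whenever $a\le a_0$. The number $a_0>0$ depends only on $K$, $\ell$ and an upper bound for the Lipschitz constants of the maps $F_j^{\pm1}$.
\end{proposition}

It is essential that $c$, unlike $a_0$, does not depend on the maps $F_j$.

\begin{proof}
We pass to a subsequence that realizes the lower limit, and extract further whenever needed. The letter $\Lambda$ denotes constants that depend on the same data as $a_0$. All our maps are bi-Lipschitz, so the chain rule up to order $r$ holds almost everywhere. We also use the following fact, which is proved by approximating $\varphi$ in $L^2$ by continuous functions:
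\begin{quote}
$(*)$ if measure-preserving homeomorphisms $u_n$ converge uniformly to a homeomorphism $u$, and $\varphi\in L^\infty$, then $\varphi\circ u_n\to\varphi\circ u$ in $L^2$.
\end{quote}

\medskip\noindent\emph{The energy defect.}
On $B$ we set
$$\Delta_{j,n}=(D^rg_{j,n}-D^rg_j)\circ w_{j,n},\qquad\sigma_n^2=\sum_j|\Delta_{j,n}|^2.$$
These functions are uniformly bounded. We may assume that $\sigma_n^2$ converges weak-$*$ in $L^\infty(B)$ to a function $\sigma^2$, with $\sigma\ge0$.

The difference $D^rg_{j,n}-D^rg_j$ tends weak-$*$ to $0$ near $w_j(B)$. By $(*)$, the indicator function of $w_{j,n}(B)$ tends in $L^2$ to that of $w_j(B)$. Expanding the squares, we obtain
$$\lim_n\sum_j\int_{w_{j,n}(B)}|D^rg_{j,n}|^2=\sum_j\int_{w_j(B)}|D^rg_j|^2+\int_B\sigma^2.$$
It is therefore enough to bound $\sigma/a$ from below on $\{\chi=1\}$.

\medskip\noindent\emph{Linearize the relation.}
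Let $H_n=F_kg_{k,n}\cdots g_{1,n}F_0$. By \eqref{e.relation}, $H_n=\theta_n^{-1}$ on $B$, and the limit of $H_n$ is the identity on $B$. Let $A_j=Dw_j$, and let $L_j(x)$ be the derivative of $F_kg_k\cdots g_{j+1}F_j$ at $g_jw_j(x)$. Almost everywhere on $B$ we have $L_j\cdot(Dg_j\circ w_j)\cdot A_j=I$ and $|\det A_j|=1$. Hence
\begin{equation}\label{e.weights}
\|L_j\|\le K_1\|A_j^{-1}\|\quad\text{and}\quad\|A_j^{-1}\|\ge1.
\end{equation}
The maps $\rho_{j,n}=(g_{j,n}-g_j)\circ w_{j,n}$ are bounded in $C^{r-1,1}$ and tend to $0$ in $C^{r-1}$.

For an $r$-linear map $\Delta$, write $\Delta[A]$ for $\Delta(A\,\cdot,\dots,A\,\cdot)$. Write $\approx$ for equality up to a term bounded pointwise by $\Lambda\sigma_n^2$ plus a term tending to $0$ in $L^2(B)$. We claim that
\begin{equation}\label{e.linear}
D^r\rho_{j,n}\approx\Delta_{j,n}[A_j],\qquad D^r(H_n-\id)\approx\sum_jL_j\,\Delta_{j,n}[A_j].
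\end{equation}

Suppose that $r\ge2$. The $r$-th derivative of a composition has one term for each factor, linear in the $r$-th derivative of that factor. Its coefficients, and all remaining terms, involve only derivatives of order less than $r$, and these converge uniformly. Write
$$D^rg_{j,n}\circ w_{j,n}=D^rg_j\circ w_{j,n}+\Delta_{j,n}$$
and apply $(*)$ to the first summand. This gives \eqref{e.linear}, with no quadratic error.

Suppose that $r=1$. Then $DH_n$ and $Dw_{j,n}$ are products of bounded matrices. By $(*)$ and the continuity of $DF_i$, each factor differs from the corresponding factor of the limit word by a term tending to $0$ in $L^2$, to which $\Delta_{i,n}$ is added in the case of the factor $Dg_{i,n}\circ w_{i,n}$. Expanding the product gives the second relation in \eqref{e.linear}. It also shows that $|Dw_{j,n}-A_j|$ is at most $\Lambda\sigma_n$ plus a term tending to $0$ in $L^2$. Since $D\rho_{j,n}=\Delta_{j,n}Dw_{j,n}$, the first relation follows.

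\medskip\noindent\emph{Extract one frequency.}
Fix $\xi\in\Xi$. Let $\hat\Delta_j$ and $R_j$ be weak-$*$ limits of
$$2\cos(n\xi(x))\,\Delta_{j,n}\quad\text{and}\quad2\cos(n\xi(x))\,D^r\rho_{j,n}.$$
By the Cauchy--Schwarz inequality, $|\hat\Delta_j|\le2\sigma$ almost everywhere. For a constant vector $u\in\ker\xi$,
$$\cos(n\xi(x))\,\partial_uD^{r-1}\rho_{j,n}=\partial_u\big(\cos(n\xi(x))\,D^{r-1}\rho_{j,n}\big),$$
and this tends to $0$ as a distribution on the interior of $B$. So the symmetric $r$-linear map $R_j$ vanishes whenever one of its arguments is in $\ker\xi$. In other words,
$$R_j=b_j\otimes\xi^{\otimes r}$$
for some measurable function $b_j\colon B\to\RR^d$.

The first relation in \eqref{e.linear} gives $|R_j-\hat\Delta_j[A_j]|\le\Lambda\sigma^2$. Composing with $A_j^{-1}$, we get
$$|b_j|\,|\xi\circ A_j^{-1}|^r\le2\sigma+\Lambda\sigma^2.$$
No two elements of $\Xi$ are proportional. By \eqref{e.wave}, any weak-$*$ limit of $2\cos(n\xi(x))D^r(H_n-\id)$ therefore equals $-a\chi\,v_\xi\otimes\xi^{\otimes r}+O(a^2)$. By \eqref{e.linear}, it differs from $\sum_jL_jR_j$ by at most $\Lambda\sigma^2$. Using \eqref{e.weights}, we conclude that almost everywhere on $\{\chi=1\}$,
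\begin{equation}\label{e.key}
a\le2K_1\sigma\sum_j\frac{\|A_j^{-1}\|}{|\xi\circ A_j^{-1}|^r}+\Lambda(\sigma^2+a^2).
\end{equation}

\medskip\noindent\emph{Choose the frequency.}
Since $\Xi$ is finite, \eqref{e.key} holds for all $\xi\in\Xi$ at almost every point of $\{\chi=1\}$. At such a point take the form $\xi$ given by Lemma~\ref{l.directions}. As $\|A_j^{-1}\|\ge1$ and $r\ge1$, each fraction in \eqref{e.key} is at most $\kappa^{-r}$. Thus
$$a\le2\ell K_1\kappa^{-r}\sigma+\Lambda(\sigma^2+a^2).$$
Let $\gamma=\kappa^r/(4\ell K_1)$, which is less than $1$, and $a_0=\min(1,1/(4\Lambda))$. If $a\le a_0$ and $\sigma<\gamma a$, the right-hand side is less than $a$. Hence $\sigma\ge\gamma a$ almost everywhere on $\{\chi=1\}$, and the proposition holds with $c=\gamma^2$.
\end{proof}

\subsection{End of the proof}

We fix $K$, $\eps<\eps_0$ and $f_0$, and write $\cB_0=\cB_0(\eps)$ and $\cB=\cB(\eps)$.

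\paragraph{\em Periodic points.}
For $n\ge1$ and $\eta>0$, consider the set of $\psi\in\cB$ such that $\Fix((f_0\psi)^n)$ contains a continuum of diameter at least $\eta$. It is closed, since a Hausdorff limit of continua is a continuum. By the conservative Kupka--Smale theorem \cite{Ro}, the diffeomorphisms $f$ for which $\Fix(f^n)$ is finite are dense in $\Diff^r_\omega(M)$. As $\cB_0$ is open in $\Diff^r_\omega(M)$ and dense in $\cB$, our closed set has empty interior. So (S1) holds on a residual subset of $\cB$.

\paragraph{\em The constant $N(\ell)$.}
Fix $\ell$. By \eqref{e.wave} there is $C_2=C_2(\ell)$ such that, for $\psi\in\cB_0$ and waves $\theta_n$ of amplitude $a$,
\begin{equation}\label{e.C2}
|D\psi\cdot D^r(\theta_n-\id)|\le C_2a\quad\text{for large }n,
\end{equation}
in the norm used for $T\psi$. With $c$ as in Proposition~\ref{p.cost}, choose an integer
\begin{equation}\label{e.N}
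N=N(\ell)>\frac{128\,C_2^2\,\ell K_1^2}{c\,\eps^2}.
\end{equation}
It does not depend on $f_0$.

\paragraph{\em Localize the relation.}
Fix $k\le\ell$ and exponents $n_0\ge N,n_1,\dots,n_{k-1}$. For $\psi\in\cB$ and $\mathbf g=(g_1,\dots,g_k)\in\cK(K)^k$, write $f=f_0\psi$ and $w=g_kf^{n_{k-1}}\cdots g_1f^{n_0}$.

Suppose that for some pair $(\psi_*,\mathbf g_*)$ this word is a simple relation at a point $x_*$. By continuity there are compact neighborhoods $\cU$ of $\psi_*$ and $\cC$ of $\mathbf g_*$, an open neighborhood $U$ of $x_*$ on which the relation holds for $(\psi_*,\mathbf g_*)$, and disjoint open sets $V_0,\dots,V_{N-1}$, each inside a chart, such that for all $(\psi,\mathbf g)\in\cU\times\cC$:
\begin{itemize}
\item for $x\in U$ and $0\le i<N$, the point $f^i(x)$ lies in $V_i$, and no other point of the strings $S_0(x),\dots,S_{k-1}(x)$ does;
\item the sets $w_j(U)$ and $g_jw_j(U)$ lie in charts that do not depend on $(\psi,\mathbf g)$.
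\end{itemize}
Then $\psi_*$ belongs to the compact set
$$\cP=\{\psi\in\cU:\ w=\id\text{ on }U\text{ for some }\mathbf g\in\cC\}.$$
The sets $\cU$, $\cC$ and $U$ can be taken from fixed countable families, and there are countably many choices of $\ell$, $k$ and the exponents. To prove that (S2) is residual, it is therefore enough to show that $\cP$ has empty interior in $\cB$.

\paragraph{\em Set up the energies.}
Assume that $\cP$ contains a non-empty open subset $\cO$ of $\cB$, and choose $\psi_0\in\cO\cap\cB_0$. We apply Lemma~\ref{l.room} at each of the points $(f_0\psi_0)^i(x_*)$, $0\le i<N$, with support in $V_i$. These points do not move, so we may assume that $|T\psi_0|<\eps/4$ at all of them. Choose a closed ball $B\subset U$ around $x_*$ such that $|T\psi_0|<\eps/4$ on each of the sets
$$B_i=(f_0\psi_0)^i(B)\subset V_i,\qquad0\le i<N.$$
All these sets have measure $|B|$.

Let $\cA$ be the set of $\psi\in\cO\cap\cB_0$ such that $\psi_0^{-1}\psi$ preserves each $B_i$ and is the identity outside their union. For $\psi\in\cA$ we still have $(f_0\psi)^i(B)=B_i$. We define
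\begin{align*}
e_i(\psi)&=\int_{B_i}|T\psi|^2,\\
E(\psi)&=\inf\Big\{\sum_j\int_{w_j(B)}|D^rg_j|^2:\ \mathbf g\in\cC,\ w=\id\text{ on }U\Big\}.
\end{align*}
The infimum is over a non-empty set, because $\cA\subset\cP$. Thus
\begin{equation}\label{e.bounds}
0\le E(\psi)\le\ell K_1^2|B|,\qquad e_i(\psi_0)\le\eps^2|B|/16.
\end{equation}

The maps $(f_0\psi)^m$, for $\psi\in\cB$ and $|m|\le\max_j|n_j|$, have uniformly bounded Lipschitz constants. Let $a_0$ be given by Proposition~\ref{p.cost} for this bound, and fix $a\in(0,a_0]$ with $C_2a<\eps/4$.

\begin{claim}
Let $\psi\in\cA$ and $0\le i<N$, with $e_i(\psi)\le\eps^2|B|/8$. There is $\psi'\in\cA$, equal to $\psi$ outside $B_i$, such that
$$e_i(\psi')\le e_i(\psi)+2C_2^2a^2|B|\quad\text{and}\quad E(\psi')\ge E(\psi)+c\,a^2|B|/4.$$
\end{claim}

\begin{proof}
By Chebyshev's inequality, the open set of interior points of $B_i$ where $|T\psi|<\eps/2$ has measure at least $|B|/2$. Choose a profile $\chi$ supported in this set with $|\{\chi=1\}|\ge|B|/3$. Let $\theta_n$ be the corresponding waves of amplitude $a$, and let $\psi_n=\psi\theta_n$. By \eqref{e.comp},
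$$T\psi_n=T\psi+D\psi\cdot D^r(\theta_n-\id)+o(1).$$
The middle term is bounded by \eqref{e.C2}, and it tends weak-$*$ to $0$ because $\theta_n\to\id$ in $C^{r-1}$. Hence $\psi_n\in\cA$ for large $n$, and
$$e_i(\psi_n)\le e_i(\psi)+C_2^2a^2|B|+o(1).$$

Choose $\mathbf g_n\in\cC$ that satisfies the relation on $U$ for $\psi_n$ and realizes $E(\psi_n)$ to within $1/n$. After extraction, $\mathbf g_n$ converges to some $\mathbf g\in\cC$, which satisfies the relation on $U$ for $\psi$.

Put $f=f_0\psi$, so that $f_0\psi_n=f\theta_n$. The strings starting in $B$ visit $V_i$ only once, at time $i$ of $S_0$. So $\theta_n$ acts only once in the relation. Permuting the word cyclically to start at that time, we obtain
$$f^i\,g_{k,n}\,f^{n_{k-1}}\cdots f^{n_1}\,g_{1,n}\,f^{n_0-i}\,\theta_n=\id\quad\text{on }B_i.$$
This has the form \eqref{e.relation}. Since $\theta_n(B_i)=B_i$, the domains of integration in Proposition~\ref{p.cost} are those in the definition of $E$. The proposition gives
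$$\liminf_nE(\psi_n)\ge E(\psi)+c\,a^2|B|/3.$$
We take $\psi'=\psi_n$ with $n$ large.
\end{proof}

\paragraph{\em Add the contributions along the string.}
Start with $\psi_0$. By \eqref{e.bounds}, the claim can be applied at least $\eps^2/(32C_2^2a^2)$ times with a given index $i$ before its hypothesis fails. These applications do not change $e_{i'}$ for $i'\ne i$. Treating $i=0,\dots,N-1$ in turn, we reach some $\psi\in\cA$ with
$$E(\psi)\ge N\cdot\frac{\eps^2}{32C_2^2a^2}\cdot\frac{c\,a^2|B|}{4}=\frac{Nc\,\eps^2}{128\,C_2^2}\,|B|.$$
By \eqref{e.N} this exceeds $\ell K_1^2|B|$, contradicting \eqref{e.bounds}. So $\cP$ has empty interior, and Theorem~\ref{t.perturb} is proved.\qed

\appendix
\section{Periodic points with a contracted direction}\label{a.periodic}

We include the standard argument for the statement used in the proof of Theorem~\ref{t.main}(b).

\begin{lemma}\label{l.periodic}
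Every $f\in\Diff^r_\omega(M)$ with a periodic point lies in the closure of $\cH$.
\end{lemma}

\begin{proof}
Let $p$ have minimal period $n$. Any small change of $D_pf^n$ among linear maps preserving $\omega$ is realized by a $C^r$-small perturbation: compose $f$ with the flow of a quadratic potential, cut off near $p$. If $\omega$ is a volume form and $d\ge3$ this suffices, because hyperbolic matrices are dense in $SL(d,\RR)$.

Assume that $\omega$ is symplectic. We first arrange that $1$ is not an eigenvalue, so that $p$ persists, and then that $f$ is smooth \cite{Ze}. After a further perturbation, either $f\in\cH$, or the eigenvalues are simple, lie on the unit circle and satisfy no non-trivial resonance. In the second case the Birkhoff normal form gives symplectic coordinates in which $f^n$ agrees at $p$, to order $r+1$, with a map
$$(\vartheta,I)\mapsto(\vartheta+\alpha(I),I),$$
where $(\vartheta,I)$ are symplectic polar coordinates. Cutting off the difference of the generating functions in a small ball, we make $f^n$ equal to this map near $p$ by a $C^r$-small perturbation.

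Fix a small $I_0$ with positive entries. Composing with the flow of a small function of $I$, we make $\alpha(I_0)$ rational. The points of the torus $\{I=I_0\}$ are now periodic, and the derivative at the period has the form $\left(\begin{smallmatrix}\mathrm{Id}&*\\0&\mathrm{Id}\end{smallmatrix}\right)$. A last perturbation multiplies it by $\left(\begin{smallmatrix}t\,\mathrm{Id}&0\\0&t^{-1}\mathrm{Id}\end{smallmatrix}\right)$ with $t>1$ close to $1$, and makes it hyperbolic.
\end{proof}

\begin{thebibliography}{BCVW}

\bibitem[Ab]{Ab} M. Ab\'ert, Group laws and free subgroups in topological groups. \emph{Bull. London Math. Soc.} {\bf 37} (2005).

\bibitem[BCVW]{BCVW} C. Bonatti, S. Crovisier, G. Vago and A. Wilkinson, Local density of diffeomorphisms with large centralizers. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} {\bf 41} (2008).

\bibitem[BCW1]{BCW1} C. Bonatti, S. Crovisier and A. Wilkinson, Centralizers of $C^1$-generic diffeomorphisms. arXiv:math/0610064.

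\bibitem[BCW2]{BCW2} C. Bonatti, S. Crovisier and A. Wilkinson, $C^1$-generic conservative diffeomorphisms have trivial centralizer. \emph{J. Mod. Dyn.} {\bf 2} (2008).

\bibitem[BCW3]{BCW3} C. Bonatti, S. Crovisier and A. Wilkinson, The $C^1$ generic diffeomorphism has trivial centralizer. \emph{Publ. Math. IH\'ES} {\bf 109} (2009). arXiv:0804.1416.

\bibitem[BK]{BK} D. Burago and B. Kleiner, Separated nets in Euclidean space and Jacobians of biLipschitz maps. \emph{Geom. Funct. Anal.} {\bf 8} (1998).

\bibitem[Bu]{Bu} L. Burslem, Centralizers of area preserving diffeomorphisms on $S^2$. \emph{Proc. Amer. Math. Soc.} {\bf 133} (2005).

\bibitem[CPZ]{CPZ} D. Cristofaro-Gardiner, R. Prasad and B. Zhang, Periodic Floer homology and the smooth closing lemma for area-preserving surface diffeomorphisms. arXiv:2110.02925.

\bibitem[DS]{DS} C. De Lellis and L. Sz\'ekelyhidi Jr., The Euler equations as a differential inclusion. \emph{Ann. of Math.} {\bf 170} (2009).

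\bibitem[EH]{EH} O. Edtmair and M. Hutchings, PFH spectral invariants and $C^\infty$ closing lemmas. arXiv:2110.02463.

\bibitem[Fu]{Fu} F. B. Fuller, The existence of periodic points. \emph{Ann. of Math.} {\bf 57} (1953).

\bibitem[Gh]{Gh} \'E. Ghys, Groups acting on the circle. \emph{Enseign. Math.} {\bf 47} (2001).

\bibitem[HW]{HW} W. Hurewicz and H. Wallman, \emph{Dimension Theory}. Princeton University Press, 1941.

\bibitem[Ko]{Ko} N. Kopell, Commuting diffeomorphisms. In \emph{Global Analysis}, Proc. Sympos. Pure Math. {\bf 14}, AMS, 1970.

\bibitem[McM]{McM} C. McMullen, Lipschitz maps and nets in Euclidean space. \emph{Geom. Funct. Anal.} {\bf 8} (1998).

\bibitem[PY]{PY} J. Palis and J.-C. Yoccoz, Rigidity of centralizers of diffeomorphisms. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} {\bf 22} (1989).

\bibitem[PR]{PR} C. Pugh and C. Robinson, The $C^1$ closing lemma, including Hamiltonians. \emph{Ergodic Theory Dynam. Systems} {\bf 3} (1983).

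\bibitem[Ro]{Ro} C. Robinson, Generic properties of conservative systems, I and II. \emph{Amer. J. Math.} {\bf 92} (1970).

\bibitem[Sm]{Sm} S. Smale, Mathematical problems for the next century. \emph{Math. Intelligencer} {\bf 20} (1998).

\bibitem[Ta]{Ta} L. Tartar, Compensated compactness and applications to partial differential equations. In \emph{Nonlinear Analysis and Mechanics: Heriot-Watt Symposium IV}, Pitman, 1979.

\bibitem[To]{To} Y. Togawa, Centralizers of $C^1$-diffeomorphisms. \emph{Proc. Amer. Math. Soc.} {\bf 71} (1978).

\bibitem[Ze]{Ze} E. Zehnder, Note on smoothing symplectic and volume-preserving diffeomorphisms. In \emph{Geometry and Topology}, Lecture Notes in Math. {\bf 597}, Springer, 1977.

\end{thebibliography}

\end{document}
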